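\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[left=1.3in,right=1.3in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{defi}{Definition}[section]
\newtheorem{prob}{Problem}[section]
\newenvironment{notas}{\medskip\noindent{\sc Notations}.}{\par\medskip}
\newenvironment{remks}{\medskip\noindent{\sc Remarks}.}{\par\medskip}
\newenvironment{ques}{\medskip\noindent{\sc Question}.}{\par\medskip}
\numberwithin{equation}{section}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\ct{\mathcal{T}}
\def\cu{\mathcal{U}}
\def\ck{\mathcal{K}}
\def\e{\varepsilon}

\begin{document}

\title[$C^0$ integrable Hamiltonians]{Smooth Arnol'd-Liouville coordinates for $C^0$ integrable Hamiltonians}
\author{Claude}
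\date{Autonomous unpublished manuscript}
\keywords{Tonelli Hamiltonian, conjugate points, $C^0$ integrability, Lagrangian foliation, Arnol'd-Liouville theorem, renormalization.}
\subjclass[2020]{37J35, 37J51, 37J40, 53D12}

\begin{abstract}
We consider smooth Tonelli Hamiltonians on $T^*\T^n$, with $n$ arbitrary, that preserve a continuous foliation by Lagrangian graphs. We prove that smooth Arnol'd-Liouville coordinates exist around a leaf as soon as the flow on this single leaf is $C^1$ conjugate to a linear flow, or is equi-Lipschitz and non-resonant, or has a closed orbit. No Diophantine condition and no transverse regularity is assumed. It follows that every smooth Tonelli Hamiltonian without conjugate points on $\T^n$ is Liouville integrable, with smooth Arnol'd-Liouville coordinates near each leaf of an open dense set, and that a Lipschitz invariant foliation is smooth on an open set of full measure. We also construct a $C^2$ Tonelli Hamiltonian that is $C^0$ integrable and not Lipschitz integrable.
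\end{abstract}

\maketitle

\section{Introduction and Main Results.}

Our starting point is the next question.

\begin{ques}
{\it Suppose that the phase space of a convex Hamiltonian is partitioned into invariant Lagrangian tori, and that we only know that these tori vary continuously. How much of the Arnol'd-Liouville theorem remains true?}
\end{ques}

Such partitions come from systems without conjugate points. Heber \cite{He} found them for Riemannian tori, and Arcostanzo, Arnaud, Bolle and Zavidovique \cite{AABZ} proved that a Tonelli Hamiltonian on $T^*\T^n$ has one if and only if it has no conjugate points. A Riemannian torus without conjugate points is flat. This is due to Croke and Kleiner \cite{CK} when the foliation is Lipschitz, and to Burago and Ivanov \cite{BI} in general. For Tonelli Hamiltonians and Finsler metrics flatness fails, and the corresponding problem is whether the system is integrable (see \cite{Ch} and the introduction of \cite{ASZ}).

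Two earlier results are close to ours. By \cite{AABZ}, if the Hamiltonian is smooth, a dense set of leaves consists of periodic orbits, and these leaves are accumulated by KAM tori. This describes no open subset of the phase space. Arnaud and Xue \cite{AX} assume some transverse regularity. They obtain continuous Arnol'd-Liouville coordinates when the foliation is $C^1$, and a bi-Lipschitz linearization of each leaf, with no information across the leaves, when it is Lipschitz.

For a smooth Hamiltonian and a foliation that is merely continuous, we show in every dimension that
\begin{itemize}
\item the existence of smooth Arnol'd-Liouville coordinates around a leaf can be read from the flow on this leaf alone;
\item these coordinates exist on an open dense set, which has full measure if the foliation is Lipschitz.
\end{itemize}

We need a few definitions. A $C^2$ function $H(x,p)$ on $T^*\T^n=\T^n\times\R^n$ is {\em Tonelli} if it is superlinear in $p$ and $\partial_p^2H$ is positive definite. Its flow is denoted by $(\varphi_t)$. Smooth means $C^\infty$.

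\begin{defi}
A Tonelli Hamiltonian is {\em $C^0$ integrable} on an open set $\cu\subset T^*\T^n$ if there are an open set $U\subset\R^n$ and a homeomorphism $(x,a)\mapsto(x,\eta_a(x))$ from $\T^n\times U$ onto $\cu$ such that each $\eta_a$ is a closed Lipschitz $1$-form with invariant graph. These graphs are the {\em leaves}. It is {\em Lipschitz integrable} on $\cu$ if moreover we can require, for some $K$,
\begin{equation}\label{ELip}
K^{-1}|a-a'|\le|\eta_a(x)-\eta_{a'}(x)|\le K|a-a'|.
\end{equation}
\end{defi}

\begin{notas}
Two cohomologous closed forms agree at some point, so distinct leaves have distinct cohomology classes. By invariance of domain we may take this class $c\in\R^n$ as the parameter, and we do so from now on. The leaf of class $c$ is $\ct_c$, the graph of $\eta_c$. The projection to $\T^n$ of the flow on a given leaf, and also its lift to $\R^n$, is denoted by $(f_t)$. A vector $\rho\in\R^n$ is {\em non-resonant} if $k\cdot\rho\ne0$ for all $k\in\Z^n\setminus\{0\}$.
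\end{notas}

\begin{defi}
A leaf is {\em regular} if it lies in the image of a smooth symplectic embedding $\phi:\T^n\times D\to\cu$, with $D$ an open ball of $\R^n$, such that every $\phi(\T^n\times\{J\})$ is a leaf.
\end{defi}

Then $H\circ\phi$ depends only on $J$. So $\phi$ gives smooth Arnol'd-Liouville coordinates, and the foliation is smooth near the leaf.

\begin{theorem}\label{Tleaf}
Let $H:T^*\T^n\to\R$ be a smooth Tonelli Hamiltonian that is $C^0$ integrable on $\cu$. For a leaf $\ct$, the following are equivalent:
\begin{enumerate}
\item $\ct$ is regular;
\item $(f_t)$ is $C^1$ conjugate to a linear flow;
\item $(f_t)$ is bi-Lipschitz conjugate to a linear flow, and acts by isometries of some continuous Riemannian metric.
\end{enumerate}
These properties hold in each of the following cases:
\begin{enumerate}
\item[(a)] $\ct$ contains a periodic orbit or a fixed point;
\item[(b)] the maps $f_t$, $t\in\R$, are equi-Lipschitz and their rotation vector is non-resonant.
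\end{enumerate}
\end{theorem}

\begin{remks}
\begin{enumerate}
\item An equi-Lipschitz flow has a rotation vector \cite[Section 2]{AX}. In (b) this vector may be Liouville, and in (2) and (3) it is arbitrary.
\item For a $C^1$ foliation, (2) holds on all leaves by \cite[Theorem 1.1]{AX}. The point of Theorem \ref{Tleaf} is that it asks nothing of the neighbouring leaves except that they exist.
\end{enumerate}
\end{remks}

\begin{theorem}\label{Tdense}
If a smooth Tonelli Hamiltonian is $C^0$ integrable on $\cu$, the union of the regular leaves is open and dense in $\cu$.
\end{theorem}

\begin{cor}\label{CLiouville}
Every smooth Tonelli Hamiltonian $H$ on $T^*\T^n$ without conjugate points is Liouville integrable. More precisely, there are smooth functions $F_1,\dots,F_n$ on $T^*\T^n$ such that $\{F_i,F_j\}=\{F_i,H\}=0$ and $dF_1,\dots,dF_n$ are independent on an open dense set.
\end{cor}

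For Lipschitz foliations, we get the transverse regularity that was missing in \cite[Theorem 1.2]{AX}, outside a closed null set.

\begin{theorem}\label{TLip}
If a smooth Tonelli Hamiltonian is Lipschitz integrable on $\cu$, every leaf with a non-resonant rotation vector is regular. The union of the regular leaves is open and has full Lebesgue measure in $\cu$.
\end{theorem}

It is asked in \cite{AABZ} whether a $C^0$ integrable Tonelli Hamiltonian can fail to be $C^1$ integrable, and in \cite[Problem A.3]{AX} whether it can fail to be Lipschitz integrable. In the $C^2$ class, where these questions are posed, the answer to both is yes.

\begin{theorem}\label{Texample}
For every $n\ge2$ there is a $C^2$ Tonelli Hamiltonian, arbitrarily $C^2$ close to $\frac12|p|^2$, that is $C^0$ integrable on $T^*\T^n$ and has a leaf on no neighbourhood of which it is Lipschitz integrable.
\end{theorem}

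We do not prove that all the leaves of a smooth Hamiltonian are regular. See the problem at the end of Section \ref{S5}.

\medskip
\noindent{\bf Plan of the proofs and comments.}
\begin{itemize}
\item Section \ref{S2} shows that the periodic leaves are dense and carry a flat metric. These are local versions of results of \cite{AABZ}, where the idea of applying \cite{BI} to an averaged metric was introduced.
\item Section \ref{S3} shows that a leaf of period $q$ has a collar of regular leaves. Its width is $1/q$, up to a loss that is polynomial in the size of the data. We use a Newton scheme in which periodic tori replace the Diophantine condition. Their effect on resonant Fourier coefficients goes back to Poincar\'e, and is central in \cite{ADK}. Exact division by the small divisors is used in an analytic setting in \cite{LS}.
\item Section \ref{S4} is the main step. The flow near an isometric leaf is a priori far from any perturbative regime. By renormalizing, in the spirit of \cite{Mac}, we show that up to time $T$ it is smooth at the spatial scale $T^{-\delta}$, for any $\delta>0$.
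\item In Section \ref{S5}, Dirichlet's theorem gives a leaf of period $q$ at distance $O(q^{-1-1/n})$ from the isometric leaf. By Section \ref{S4}, its collar is wider than this distance. This use of simultaneous approximation is borrowed from Lochak \cite{Lo}.
\item Appendix \ref{AppA} proves Theorem \ref{Texample} by successive conjugations, as in \cite{AK}.
\end{itemize}

\section{The periodic leaves are dense and carry a flat metric}\label{S2}

In Sections \ref{S2} to \ref{S5}, $H$ is smooth, Tonelli and $C^0$ integrable on $\cu$. Here we describe the leaves that contain a closed orbit.

Let $\mathcal L$ be the Lagrangian of $H$, and let $\alpha$ and $\beta$ be Mather's functions, which are convex and Legendre dual to each other. We use the following standard facts \cite{F,M}. On $\ct_c$ we have $H=\alpha(c)$. Therefore
\begin{equation}\label{Ecal}
\mathcal L(x,v)-\eta_c(x)\cdot v+\alpha(c)\ge0,
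\end{equation}
with equality exactly when $v=\partial_pH(x,\eta_c(x))$. So the orbits in $\cu$ minimize the action and have no conjugate points. Finally, the minimal action in $\R^n$ from $x$ to $x+t\rho$ in time $t$ is $t\beta(\rho)+o(t)$ as $t\to\infty$.

As in \cite[Section 3]{AX}, $\alpha$ is strictly convex on every ball of $U$. Indeed, for $c\ne c'$ the form $\eta_{(c+c')/2}$ equals $\frac12(\eta_c+\eta_{c'})$ at some point $x$, and $H(x,\cdot)$ is strictly convex. In particular, a subgradient $\rho\in\partial\alpha(c)$ with $c\in U$ is a subgradient at no other class.

\begin{proposition}\label{Pper}
Let $q>0$, $m\in\Z^n$ and $c\in U$. The following are equivalent:
\begin{enumerate}
\item some orbit of $\ct_c$ satisfies $x(q)=x(0)+m$;
\item $m/q\in\partial\alpha(c)$;
\item $\eta_c$ is smooth and $f_q(x)=x+m$ for all $x$.
\end{enumerate}
We then say that $\ct_c$ is {\em $q$-periodic}. The classes of the periodic leaves are dense in $U$.
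\end{proposition}

\begin{proof}
Assume (1). The action of this orbit on $[0,q]$ is $c\cdot m-q\alpha(c)$. By \eqref{Ecal} it is at least $c'\cdot m-q\alpha(c')$ for all $c'\in U$. This gives (2).

Assume (2), so that $\beta(m/q)=c\cdot m/q-\alpha(c)$. Fix $x$, and let $\gamma_j$ minimize the action from $x$ to $x+jm$ in time $jq$. The mean of the left side of \eqref{Ecal} along $\gamma_j$ tends to $0$. So for large $j$ the corresponding orbit meets $\cu$, and lies in a leaf. By the first implication, $m/q$ is a subgradient at the class of this leaf, which is therefore $\ct_c$. Hence $f_{jq}(x)=x+jm$ for all large $j$, and $f_q(x)=x+m$. As there are no conjugate points, the implicit function theorem shows that $\eta_c$ is smooth. This gives (3), which implies (1).

For the density, take a closed ball of $U$ and a subgradient $\rho_0$ at its centre. For $\rho$ near $\rho_0$, the minimum of $\alpha(c)-\rho\cdot c$ on the ball is attained in the interior, by strict convexity. We choose $\rho$ rational.
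\end{proof}

Let $\ct$ be a $C^1$ leaf, the graph of $\eta$, and put $g(x)=\partial_p^2H(x,\eta(x))$. In the frame $(\delta x,\delta p-D\eta\,\delta x)$, the linearized flow along $\ct$ is upper triangular with diagonal blocks $Df_t$ and $Df_t^{-\top}$. Writing $\varphi_t=(x_t,p_t)$, variation of constants gives the third block:
\begin{equation}\label{Etwist}
\frac{\partial x_t}{\partial p}=Df_t\int_0^tDf_s^{-1}\,(g\circ f_s)\,Df_s^{-\top}\,ds .
\end{equation}
If $\ct$ is $q$-periodic, we define its {\em mean torsion} by $\bar g(x)=\frac1q\frac{\partial x_q}{\partial p}(x,\eta(x))$. It is the average of the cometric $g$ over the periodic flow $(f_t)$, so it is a smooth invariant cometric on $\T^n$.

\begin{proposition}\label{Pflat}
For every periodic leaf there is a smooth diffeomorphism $\theta$ of $\T^n$, homotopic to the identity, that sends $\bar g$ to a constant cometric $B$ and $(f_t)$ to a linear flow.
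\end{proposition}

\begin{proof}
Translate by $\eta$, so that the leaf is the zero section. The symplectic map $\varphi_q$ fixes it pointwise. Expanding its generating function, we get
$$\varphi_q(x,p)=\Big(x+q\bar gp+O(|p|^2),\ p-\tfrac q2\partial_x\bar g(p,p)+O(|p|^3)\Big).$$
In the coordinates $(x,P)$ with $p=\e P$, this is an Euler scheme of step $q\e$ for the geodesic flow $(\psi_t)$ of $\bar g$, with a $C^1$ error $O(\e^2)$. Let $\hat f_s$ be the cotangent lift of $f_s$. In the same coordinates, $\hat f_{-s}\circ\varphi_s=\mathrm{id}+O(\e)$ in $C^1$ for $s\in[0,q]$. Hence $\hat f_{-t/\e}\circ\varphi_{t/\e}$ converges to $\psi_t$ in $C^1$ as $\e\to0$, locally uniformly in $t$.

Follow the image of a vertical subspace under these maps. Before the limit, it is transverse to the vertical for $t>0$, because $\hat f_s$ preserves the vertical and $H$ has no conjugate points in $\cu$. If $\bar g$ had conjugate points, some piece of a limit path with transverse endpoints would have non-zero Maslov index, since all crossings have the same sign. This contradicts the stability of the index.

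So $\bar g$ has no conjugate points, and it is flat by \cite{BI}. We take flat coordinates for $\theta$. A flow of isometries of a flat torus is linear.
\end{proof}

\section{A periodic leaf has a wide collar of regular leaves}\label{S3}

This section is devoted to the next statement. What matters in it is the dependence on the period.

\begin{proposition}\label{Pcollar}
There are integers $r$ and $\kappa$, depending only on $n$, with the following property. For every compact $\ck\subset\cu$ and every $K\ge1$ there is $\Lambda_0$ such that, if the graph of $\eta$ is a $q$-periodic leaf contained in $\ck$, with $q\ge1$, and if
$$K^{-1}\le\bar g\le K,\qquad \|\eta\|_{C^r}+\|\bar g\|_{C^r}\le\Lambda,\qquad\Lambda\ge\Lambda_0,$$
then every leaf that meets $\{|p-\eta(x)|\le q^{-1}\Lambda^{-\kappa}\}$ is regular.
\end{proposition}

The Newton scheme uses the foliation only through the following property.

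\begin{defi}
A Hamiltonian on an open subset of $T^*\T^n$ has {\em property (P)} if, for every $T>0$, each fixed point of its time-$T$ map lies in an $n$-dimensional submanifold of fixed points of this map.
\end{defi}

By Proposition \ref{Pper}, $H$ has (P) on $\cu$. The property is preserved by restriction to open sets, by changes of coordinates and by constant changes of time.

\begin{notas}
We put $D_s=\{J\in\R^n:|J|<s\}$, and $\|\cdot\|_j$ is the $C^j$ norm on the current domain. In this section $C\ge1$ stands for exponents that depend only on $n$. The constants implied by $\lesssim$ and $O(\cdot)$ depend only on $n$, $K$ and the orders of differentiation.
\end{notas}

\begin{proposition}\label{PNewton}
There is $R=R(n)$, and for every $K\ge1$ there is $\e_*>0$, such that the following holds. Let $\omega\in\R^n$ be arbitrary and $K^{-1}\le B\le K$. Let $G$ be smooth on $\T^n\times\overline{D_2}$, with $\|G-\frac12B(J,J)\|_R\le\e_*$, and assume that $\mathcal H=\omega\cdot J+G(\theta,J)$ has (P) on $\T^n\times D_2$.

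Then there is a smooth symplectic embedding $\Phi:\T^n\times D_1\to\T^n\times D_2$, whose image contains $\T^n\times D_{1/2}$, such that $\mathcal H\circ\Phi$ is a function of $J$ with positive definite Hessian.
\end{proposition}

\subsection{The resonant coefficients are quadratically small}

Consider $\mathcal H=\omega\cdot J+G$ on $\T^n\times D_s$, with $1\le s\le2$ and with property (P). Let $h(J)$ be the mean of $G$ in $\theta$, and put
$$f=G-h=\sum_{k\ne0}f_k(J)e^{2\pi ik\cdot\theta},\qquad\e=\|f\|_0.$$
We assume, for some $R\ge n+20$, that
\begin{equation}\label{Eind}
\|G-\tfrac12B(J,J)\|_2\le\tfrac1{2K},\qquad\|D^jG\|_0\le L^{j-2}\quad(3\le j\le R),\qquad\e\le L^{-a}.
\end{equation}
The exponent $a$ is large in terms of $n$, and $L$ is large in terms of $n$, $K$ and $R$. We set
$$T=L^3,\qquad Q=L^{5/4},\qquad\e'=L^2\e^{9/10}.$$
By interpolation, $\|f\|_2\lesssim\e'$.

\begin{lemma}\label{Lres}
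Let $J_*\in D_{s-1/L}$ satisfy $\omega+\nabla h(J_*)=m/T$ with $m\in\Z^n$. Then $|f_k(J_*)|\lesssim L^C\e'^2$ for all $k\ne0$ such that $k\cdot m=0$.
\end{lemma}

\begin{proof}
Let $\phi_t$ and $\phi^0_t$ be the flows of $\mathcal H$ and of $\omega\cdot J+h$. Then $\phi^0_{-t}\circ\phi_t$ is generated by $f\circ\phi_t^0$, whose $C^2$ norm is $O(T^2\e')$ for $0\le t\le T$. So, for these times, $\phi_t$ is defined on $\{|J-J_*|\le L^{-2}\}$ and differs there from $\phi_t^0$ by $O(L^C\e')$ in $C^1$.

Since $D^2h\ge\frac1{2K}$, for each $\theta$ there is a unique $J(\theta)$ in this ball such that
$$\phi_T(\theta,J(\theta))=(\theta+m,J'(\theta))$$
for some $J'(\theta)$. It is smooth in $\theta$, and $J(\theta)=J_*+O(L^C\e')$. Let $\Gamma$ be its graph. The map $\phi_T$ is exact symplectic, so the form $(J'-J)\cdot d\theta$ is exact and vanishes somewhere (compare \cite{BK}). Thus $\Gamma$ contains a fixed point of $\phi_T$.

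All the fixed points near such a point lie in $\Gamma$, by the uniqueness of $J(\theta)$. By (P), the fixed points therefore form an open subset of $\Gamma$. This subset is also closed, so it is $\Gamma$. Hence $\int_0^T\partial_\theta f\circ\phi_t\,dt=0$ on $\Gamma$. Replacing the orbits by the unperturbed ones, we get
$$\Big|\frac1T\int_0^T\partial_\theta f(\theta+tm/T,J_*)\,dt\Big|\lesssim L^C\e'^2$$
for all $\theta$. We conclude by taking the $k$-th Fourier coefficient.
\end{proof}

\subsection{One step of the scheme}

For $j\ge3$, put $N_j=\max_{3\le i\le j}L^{2-i}\|D^iG\|_0$.

\begin{lemma}\label{Lstep}
There is a smooth function $\chi$ on $\T^n\times\R^n$, whose definition does not involve $R$, with the following properties. Its time-one map $\Psi$ sends $\T^n\times D_{s-3/L}$ into $\T^n\times D_s$. If $\mathcal H\circ\Psi=\omega\cdot J+G_+$ on $\T^n\times D_{s-3/L}$, then
\begin{enumerate}
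\item $\|\chi\|_j\lesssim Q^jL^C\e'$ for all $j\ge0$;
\item $\|G_+-h\|_0\lesssim L^C(\e^{9/5}+L^{-R/4})$;
\item $\|D^jG_+\|_0\lesssim(1+N_j)Q^{j-2}$ for all $j\ge3$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $b(J)$ be a cutoff function supported in $D_{s-1/L}$, equal to $1$ on $D_{s-2/L}$, with $\|b\|_j\lesssim L^j$. The map $J\mapsto\rho=\omega+\nabla h(J)$ is a bi-Lipschitz embedding. Its derivatives of order $j\in[1,R-1]$, and those of its inverse, are $O(L^{j-1})$. Define $F_k(\rho)=b(J)f_k(J)$, extended by zero to $\R^n$. Then $\|F_k\|_1\lesssim L\e'$, and $\|F_k\|_j\lesssim L^j$ for $j\le R-1$.

Let $0<|k|\le Q$. The hyperplane $k^\perp$ is spanned by the integer vectors $k_ie_j-k_je_i$, so the points $m/T$ with $m\in\Z^n\cap k^\perp$ are $O(Q/T)$-dense in it. Put $\mu=\sup_{k^\perp}|F_k|$. Lemma \ref{Lres} and interpolation on $k^\perp$ give
$$\mu\lesssim L^C\e'^2+\frac QT\,L\,\mu^{1-\frac1{R-1}}.$$
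Since $QL/T=L^{-3/4}$, Young's inequality yields
\begin{equation}\label{Ehyp}
\sup_{k^\perp}|F_k|\lesssim L^C\e'^2+L^{-3(R-1)/4}.
\end{equation}

Let $\pi_k$ be the orthogonal projection on $k^\perp$. With $\rho=\omega+\nabla h(J)$, set
$$u_k(J)=b(J)\frac{F_k(\rho)-F_k(\pi_k\rho)}{2\pi i\,k\cdot\rho}
=\frac{b(J)}{2\pi i|k|^2}\int_0^1k\cdot\nabla F_k\big(\pi_k\rho+t(\rho-\pi_k\rho)\big)\,dt.$$
The last expression has no small divisor. It shows that $\|u_k\|_0\lesssim L^C\e'$, and that $\|u_k\|_j\lesssim L^{C+j}$ for $j\le R-2$. The same bounds hold for
$$(k\cdot\omega)u_k=\frac b{2\pi i}\big(F_k(\rho)-F_k(\pi_k\rho)\big)-(k\cdot\nabla h)u_k .$$
This is why nothing depends on the size of $\omega$.

Fix a real Schwartz function on $\R^n$ whose Fourier transform equals $1$ near $0$. Let $S_Q$ be the convolution with this function at scale $1/Q$, and define
$$\chi=\sum_{0<|k|\le Q}(S_Qu_k)(J)\,e^{2\pi ik\cdot\theta}.$$
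For all $j$ we have
\begin{equation}\label{Echi}
\|\chi\|_j+\|\omega\cdot\partial_\theta\chi\|_j\lesssim Q^jL^C\e'\le Q^{j-3},
\end{equation}
where the last inequality holds because $a$ is large. This proves (1). It also shows that the flow $\Psi_t$ of $\chi$ satisfies $\|\Psi_t-\mathrm{id}\|_j\lesssim Q^{j-2}$ for $t\in[0,1]$, which gives the inclusion of the domains.

The operator $S_Q$ changes $u_k$ and $(k\cdot\omega)u_k$ by $O(L^C(L/Q)^{R-2})$. The modes $|k|>Q$ of $f$ have a sum $O(Q^n(L/Q)^R)$. Together with \eqref{Ehyp}, this gives on $\T^n\times D_{s-2/L}$
$$(\omega+\nabla h)\cdot\partial_\theta\chi=f+O\big(L^C(\e'^2+L^{-R/4})\big).$$
The derivative of $\mathcal H$ along $\Psi_t$ is the sum of $-(\omega+\nabla h)\cdot\partial_\theta\chi$ and of the bracket of $f$ and $\chi$. This bracket is $O(L^C\e'^2)$, and the sum has $C^1$ norm $O(L^C\e')$. Taylor's formula at order two now proves (2).

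Finally,
\begin{equation}\label{EGplus}
G_+=G\circ\Psi-\int_0^1(\omega\cdot\partial_\theta\chi)\circ\Psi_t\,dt .
\end{equation}
So (3) follows from the chain rule, \eqref{Echi} and the bounds on $\Psi_t$.
\end{proof}

\subsection{Proof of Proposition \ref{PNewton}}

Let $C$ be the largest exponent met above. Fix $a\ge20C$, large enough for the two lemmas, and $R\ge\max(8a,n+20)$. Take $L_0$ large, $\e_*=\frac12L_0^{-a}$ and $s_0=2$. We apply Lemma \ref{Lstep} repeatedly, with $L_{\nu+1}=L_\nu^{3/2}$ and $s_{\nu+1}=s_\nu-3/L_\nu$.

Let us check that \eqref{Eind} persists. Point (2) gives $\e_{\nu+1}\le L_{\nu+1}^{-a}$. Point (3) gives, for every $j$,
\begin{equation}\label{EN}
N_{j,\nu+1}\lesssim(1+N_{j,\nu})L_\nu^{-1/4},
\end{equation}
and so $N_{R,\nu+1}\le1$. By interpolation, $\|G_{\nu+1}-G_\nu\|_2\le1/L_\nu$. As $\sum1/L_\nu$ is small, the first condition in \eqref{Eind} and the inequality $s_\nu\ge1$ hold at all steps.

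Now fix any $R'\ge R$. By \eqref{EN}, $N_{R',\nu}\to0$. So for large $\nu$, \eqref{Eind} holds with $R'$ in place of $R$, and so does point (2). Writing $\e_\nu=L_\nu^{-a_\nu}$, we obtain
$$a_{\nu+1}\ge\min\big(\tfrac{11}{10}a_\nu,\ \tfrac17R'\big)$$
for large $\nu$. Hence $a_\nu\to\infty$. By point (1), $\sum_\nu\|\Psi_\nu-\mathrm{id}\|_j$ is finite for every $j$, and it is small for $j=1$. The maps $\Psi_0\circ\dots\circ\Psi_\nu$ thus converge in $C^\infty$ to a symplectic diffeomorphism $\Phi$ that is $C^1$ close to the identity. On $\T^n\times D_1$, the function $\mathcal H\circ\Phi$ does not depend on $\theta$, and its Hessian is at least $\frac1{2K}$.\qed

\subsection{Proof of Proposition \ref{Pcollar}}

Take $r=R+5$. Constants that depend on $H$, $\ck$ and $K$ are absorbed in powers of $\Lambda$ by the choice of $\Lambda_0$.

Let $\theta$ and $B$ be given by Proposition \ref{Pflat}, and let $\rho$ be the frequency of the linear flow. The lift of $\theta$ is an isometry at bounded distance from the identity. Comparing large distances gives $K^{-1}\le B\le K$, and then $|D\theta|,|D\theta^{-1}|\le K$. The forms $d\theta_i$ are parallel, so $D^2\theta$ is the product of $D\theta$ by the Christoffel symbols of $\bar g$. Hence the derivatives of $\theta^{\pm1}$ up to order $r+1$ are at most $\Lambda^C$.

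In the symplectic coordinates $(\theta,I)$ defined by $p=\eta(x)+D\theta(x)^\top I$, we have
$$H=\mathrm{const}+\rho\cdot I+\tfrac12\tilde g(\theta)(I,I)+O(|I|^3),$$
with $C^r$ norm at most $\Lambda^C$ on $\{|I|\le1\}$. The mean of $\tilde g$ on each orbit of the $q$-periodic linear flow is $B$. Therefore
$$S(\theta)=\frac1q\int_0^qt\,(\tilde g-B)(\theta+t\rho)\,dt$$
satisfies $\rho\cdot\partial_\theta S=\tilde g-B$ and $\|S\|_{r-2}\le q\Lambda^C$.

Put $I=\sigma J/q$ with $\sigma$ small, and rescale the time. The flow is then generated by $\omega\cdot J+G$, where $\omega=q\rho/\sigma$ and $\|G-\frac12\tilde g(J,J)\|_{r-3}\le\sigma\Lambda^C$ on $\T^n\times D_3$. The function $\chi=\frac\sigma{2q}S(J,J)$ satisfies there
$$\|\chi\|_{r-2}\le\sigma\Lambda^C,\qquad\omega\cdot\partial_\theta\chi=\tfrac12(\tilde g-B)(J,J).$$
By \eqref{EGplus}, its time-one map replaces $G$ by a function $G_+$ with $\|G_+-\frac12B(J,J)\|_R\le\sigma\Lambda^C$ on $\T^n\times\overline{D_2}$. Choose $\sigma=\Lambda^{-C-1}$. For $\Lambda_0$ large this domain lies in $\cu$, and Proposition \ref{PNewton} applies. We get smooth Arnol'd-Liouville coordinates on a set that contains $\{|I|\le\sigma/4q\}$. This set contains the announced collar, for a suitable $\kappa=\kappa(n)$.

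It remains to see that the invariant tori of these coordinates are leaves. The Hessian is non-degenerate, so the flow is minimal on a dense set of them. The class of the leaf through a point is a continuous first integral. It is constant on the minimal tori, hence on all of them. Each torus is thus contained in a leaf, and equals it by invariance of domain.\qed

\section{Near an isometric leaf the flow loses its smoothness slowly}\label{S4}

In this section $\ct$ is a leaf, the graph of $\eta$, that satisfies condition (3) of Theorem \ref{Tleaf}. We bound the higher derivatives of the flow near $\ct$ over long times.

By \cite[Theorem 2]{Ar}, an invariant Lagrangian graph whose time-one map is bi-Lipschitz conjugate to a rotation is $C^1$. So \eqref{Etwist} applies. Let $K$ be a Lipschitz constant for all the $f_t$, $t\in\R$. Then there is $C_0$ such that, on $\ct$ and for $t>0$,
\begin{equation}\label{EC0}
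\Big|\frac{\partial x_t}{\partial p}\Big|\le C_0t,\qquad\Big|\Big(\frac{\partial x_t}{\partial p}\Big)^{-1}\Big|\le\frac{C_0}t .
\end{equation}
We put $C_1=8K^2(1+C_0)$, and we fix an even integer $j\ge4$.

\begin{notas}
A {\em chart} is a triple $(T,\ell,\lambda)$, where $T,\ell>0$ and $\lambda$ is a smooth closed $1$-form on $\T^n$. It defines coordinates $(\xi,P)$ on $T^*\R^n$ by
$$x=\ell\xi,\qquad p=\lambda(x)+\frac\ell TP.$$
In these coordinates $\varphi_t$ becomes a symplectic map $F_t=(X_t,\Pi_t)$, the leaf becomes the graph of a closed form $\zeta(\xi)$, and $f_t$ becomes $\tilde f_t(\xi)=f_t(\ell\xi)/\ell$. Note that
\begin{equation}\label{EPX}
\partial_PX_t=\frac1T\frac{\partial x_t}{\partial p}.
\end{equation}
\end{notas}

\begin{defi}
A chart is {\em good} if $|\zeta|\le\frac12$ and if, for $0\le t\le T$, we have on $\{|P|\le1\}$
$$|DF_t|\le C_1,\qquad|D^iF_t|\le1\quad(2\le i\le j).$$
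\end{defi}

\begin{proposition}\label{Prenorm}
There are an integer $A\ge2$ and good charts $(T_\nu,\ell_\nu,\lambda_\nu)$, $\nu\ge0$, such that
$$\ell_\nu=\ell_0A^{-\nu},\qquad T_\nu=T_0A^{\nu(j/2-1)},\qquad\|\lambda_\nu\|_{C^i}=O(\ell_\nu^{-i})\quad(0\le i\le j).$$
In particular $1/\ell_\nu=O(T_\nu^{2/(j-2)})$.
\end{proposition}

In the two lemmas below, the implied constants depend only on $H$, $\ct$ and $j$. We write $o(1)$ for quantities that tend to $0$ with $\ell$. The invariant metric is used only through the following fact, which holds uniformly in $t\in\R$ and $\xi_0\in\R^n$:
\begin{equation}\label{Eaff}
\tilde f_t(\xi)=\tilde f_t(\xi_0)+M(\xi-\xi_0)+o(1)\qquad\text{for }|\xi-\xi_0|\le1,
\end{equation}
for some matrix $M=M(t,\xi_0,\ell)$. Indeed, the maps $y\mapsto\tilde f_t(\xi_0+y)-\tilde f_t(\xi_0)$ are $K$-bi-Lipschitz. Since the metric is continuous, each of their limits as $\ell\to0$ is an isometry between two Euclidean norms, and so is linear.

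\subsection{The first chart}

\begin{lemma}\label{Lfirst}
There is $T_0>0$ such that, for every small $\ell$, some chart $(T_0,\ell,\lambda)$ is good.
\end{lemma}

\begin{proof}
Let $\lambda$ be the convolution of $\eta$ with an even mollifier at scale $\ell$. Then $|\eta-\lambda|\lesssim\ell$, so $|\zeta|\lesssim T$. Moreover $|D^i\lambda|\lesssim\ell^{1-i}$ for $i\ge1$.

Let $E(x)=H(x,\lambda(x))-\alpha$, where $\alpha$ is the value of $H$ on $\ct$. We claim that $|D^iE|\lesssim\ell^{2-i}$ for $i\ge0$. Let $H^1$ be the affine Taylor polynomial of $H$ at $(x_0,\eta(x_0))$. For $|x-x_0|\lesssim\ell$ we have $H^1(x,\eta(x))-\alpha=O(\ell^2)$. The convolution of this function is $H^1(x,\lambda(x))-\alpha$, which therefore satisfies the claimed bounds at $x_0$. So does $(H-H^1)(x,\lambda(x))$, by the chain rule.

With $T$ as unit of time, $F_t$ is generated by
$$\frac{T^2}{\ell^2}E(x)+\frac T\ell\,\partial_pH(x,\lambda(x))\cdot P+\int_0^1(1-s)\,\partial_p^2H\Big(x,\lambda(x)+\frac{s\ell}TP\Big)(P,P)\,ds,$$
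where $x=\ell\xi$. Fix $T\le1$ and let $\ell\to0$. On $\{|P|\le2\}$, the derivative $\partial_\xi$ of this function and its derivatives of orders $2$ to $j+1$ are $O(T)+o(1)$. The only exception is $\partial_P^2$, which is at most $C_0+o(1)$. The chart is thus good if we take $T=T_0$ small and then $\ell$ small.
\end{proof}

\subsection{The renormalization step}

\begin{lemma}\label{Lrenorm}
There are an integer $A\ge2$ and $\ell_*>0$ with the following property, where $N=A^{j/2-1}$. If $(T,\ell,\lambda)$ is good and $\ell\le\ell_*$, then there is a good chart $(NT,\ell/A,\lambda_+)$ with
$$\lambda_+(x)=\lambda(x)+\frac\ell T\zeta'(x/\ell),\qquad\|\zeta'\|_{C^j}\lesssim1 .$$
\end{lemma}

\begin{proof}
The implied constants will not depend on $A$. We choose $A$ large first, and then $\ell_*$ so small that the terms $o(1)$ are negligible with respect to all the powers of $A$ that appear. Note that $NA^{1-j}=1/(AN)$.

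\smallskip
{\it Step 1: the leaf is very close to a smooth graph.} Fix $\xi_0$, and let $\mathsf a$ be the affine map given by \eqref{Eaff} for $t=T$. By \eqref{EC0} and \eqref{EPX}, $\partial_PX_T$ has a bounded inverse at $(\xi_0,\zeta(\xi_0))$. The implicit function theorem gives a function $\hat\zeta$, on a ball around $\xi_0$ of radius bounded from below, such that
$$X_T(\xi,\hat\zeta(\xi))=\mathsf a(\xi),\qquad\hat\zeta(\xi_0)=\zeta(\xi_0),\qquad\|\hat\zeta\|_{C^j}\lesssim1 .$$
On the other hand, $\zeta$ is continuous and $X_T(\xi,\zeta(\xi))=\tilde f_T(\xi)=\mathsf a(\xi)+o(1)$. Hence $\zeta=\hat\zeta+o(1)$ on this ball.

Fix a smooth compactly supported kernel of mass $1$ whose moments of orders $1$ to $j-1$ vanish. Let $\zeta'$ be the convolution of $\zeta$ with this kernel at scale $1/A$. It is a smooth closed periodic form. Comparing with $\hat\zeta$ near each point, we find
\begin{equation}\label{Ezeta}
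\|\zeta'\|_{C^j}\lesssim1,\qquad|\zeta-\zeta'|\lesssim A^{-j}.
\end{equation}

\smallskip
{\it Step 2: the derivatives along this graph are very small.} Let $0\le t\le T$, and let $(X',\Pi')$ be the expression of $\varphi_t$ in the chart $(T,\ell,\lambda_+)$. Its derivatives of orders $1$ to $j$ are $O(1)$ on $\{|P|\le\frac14\}$. In this chart the invariant leaf is at distance $O(A^{-j})$ from $\{P=0\}$. So \eqref{Eaff} gives, on each unit ball,
$$X'(\xi,0)=\mathrm{const}+M\xi+O(A^{-j}),\qquad\Pi'(\xi,0)=O(A^{-j}).$$
By interpolation, at $P=0$,
\begin{equation}\label{Eint1}
\partial_\xi^{i}(X'-M\xi)=O(A^{i-j}),\qquad\partial_\xi^i\Pi'=O(A^{i-j})\qquad(1\le i\le j).
\end{equation}
The map is symplectic, so $(\partial_\xi X')^\top\partial_P\Pi'-(\partial_\xi\Pi')^\top\partial_PX'=\mathrm{Id}$. This gives $\partial_P\Pi'=M^{-\top}+O(A^{1-j})$ at $P=0$. Interpolating again, we get at $P=0$
\begin{equation}\label{Eint2}
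\partial_\xi^{i-1}\big(\partial_P\Pi'-M^{-\top}\big)=O(A^{i-j})\qquad(1\le i\le j).
\end{equation}

\smallskip
{\it Step 3: rescaling.} In the chart $(NT,\ell/A,\lambda_+)$, the same map $\varphi_t$ is
$$F^+(\xi,P)=\Big(A\,X'\big(\tfrac\xi A,\tfrac P{AN}\big),\ AN\,\Pi'\big(\tfrac\xi A,\tfrac P{AN}\big)\Big).$$
By \eqref{Ezeta}, the leaf is now a graph of size $O(1/(AN))$, which is less than $\frac12$. We claim that
\begin{equation}\label{Esmall}
|D^iF^+|\lesssim\frac1{AN}\quad\text{on }\{|P|\le3C_1\}\qquad(2\le i\le j).
\end{equation}
The rescaling multiplies $\partial_\xi^{i-b}\partial_P^bX'$ by $A^{1-i}N^{-b}$, and $\partial_\xi^{i-b}\partial_P^b\Pi'$ by $A^{1-i}N^{1-b}$. These factors are at most $1/(AN)$, except when $i<j$ and the derivative is $\partial_\xi^iX'$, $\partial_\xi^{i-1}\partial_P\Pi'$ or $\partial_\xi^i\Pi'$. For these three we expand in the second variable, which is $O(1/(AN))$, and we use \eqref{Eint1} and \eqref{Eint2}. The first two contribute
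$$A^{1-i}\,O\Big(A^{i-j}+\frac1{AN}\Big).$$
The third contributes
$$NA^{1-i}\,O\Big(A^{i-j}+\frac{A^{i+1-j}}{AN}+\frac1{(AN)^2}\Big),$$
where for $i=j-1$ we stop the expansion at first order. Both quantities are $O(1/(AN))$, and \eqref{Esmall} follows.

The same computation with $i=1$ shows that, at each point of the leaf,
\begin{equation}\label{Elin}
DF^+=\begin{pmatrix}M&W/N\\0&M^{-\top}\end{pmatrix}+O\Big(\frac1{AN}\Big).
\end{equation}
Here $|W|\le C_0$, by \eqref{EC0} and \eqref{EPX}. By \eqref{Esmall}, formula \eqref{Elin} holds with the same $M$ and $W$ on the ball of radius $2C_1$ around this point.

\smallskip
{\it Step 4: composition.} For $t\le NT$, the map $\varphi_t$ is a product of at most $N$ maps $F^+$ as above. Take a point $z$ with $|P|\le1$. Let $z_0$ be the point of the leaf with the same $\xi$, and let $z_1,z_2,\dots$ be its successive images.

Along $(z_l)$, a product of consecutive matrices $M$ is the linear part of an affine map that approximates some $\tilde f_s$ up to $o(1)$ on a ball of radius $1/(2K)$. So this product and its inverse have norm at most $2K$. It follows that all products of consecutive triangular matrices in \eqref{Elin} have norm at most $2K+4K^2C_0\le C_1/2$.

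There are at most $N$ factors, and each error is $O(1/(AN))$. Consider an orbit that stays within $2C_1$ of $(z_l)$. By the discrete Gronwall inequality, the derivative of any partial composition along it has norm at most $\frac12C_1e^{O(1/A)}\le C_1$. The segment $[z_0,z]$ has length at most $\frac32$. By induction on $l$, its images therefore do stay within $2C_1$ of $z_l$.

Now let $2\le i\le j$. By the chain rule, the $i$-th derivative of the composition at $z$ is a sum of $O(N)$ terms. Each term is the product of the first derivative of a partial composition, of one derivative of order at least $2$ of one factor, and of derivatives of order less than $i$ of a partial composition. By \eqref{Esmall} and induction on $i$, the sum is $O(1/A)$. It is at most $1$ for $A$ large, so the new chart is good.
\end{proof}

Proposition \ref{Prenorm} follows by starting from Lemma \ref{Lfirst} with $\ell_0\le\ell_*$ and iterating Lemma \ref{Lrenorm}. The bounds on $\lambda_\nu$ are obtained by summing the increments.

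\section{Proofs of the main theorems}\label{S5}

\subsection{Proof of Theorem \ref{Tleaf}}

A regular leaf is a smooth submanifold and a Lipschitz graph, hence a smooth graph. So (1) implies (2). Pulling back the flat metric shows that (2) implies (3).

\smallskip
{\it (3) implies (1).} Let $r$ and $\kappa$ be given by Proposition \ref{Pcollar}. Choose an even $j>r$ so large that $\delta=2/(j-2)$ satisfies
\begin{equation}\label{Edelta}
\delta r\kappa<1/n,
\end{equation}
and take the charts of Proposition \ref{Prenorm}. In this proof, the implied constants may depend on everything except $q$.

After composing with a linear automorphism, we may assume that the bi-Lipschitz conjugacy is homotopic to the identity. Let $\rho$ be the frequency of the linear flow. By Dirichlet's theorem, there are arbitrarily large integers $q$, and vectors $m\in\Z^n$, with $|q\rho-m|\lesssim q^{-1/n}$. Then
$$|f_q(x)-x-m|\lesssim q^{-1/n}\qquad\text{for all }x.$$
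We work in the chart $(T,\ell,\lambda)=(T_\nu,\ell_\nu,\lambda_\nu)$ for which $T_{\nu-1}<q\le T_\nu$. Thus $q\le T\lesssim q$ and $1/\ell\lesssim q^\delta$.

Consider the equation $X_q(\xi,P)=\xi+m/\ell$. The point $P=\zeta(\xi)$ solves it up to an error $O(q^{-1/n}/\ell)$, which tends to $0$. At this point $\partial_PX_q$ has a bounded inverse, by \eqref{EC0} and \eqref{EPX}. Since the chart is good, for large $q$ there is a locally unique solution $P(\xi)=\zeta(\xi)+O(q^{-1/n}/\ell)$. It is smooth, and its derivatives up to order $j$ are $O(1)$. Put $\eta^*(x)=\lambda(x)+\frac\ell TP(x/\ell)$. Then
\begin{equation}\label{Edist}
|\eta^*-\eta|\lesssim q^{-1-1/n}.
\end{equation}
So the graph of $\eta^*$ lies in a fixed compact neighbourhood $\ck\subset\cu$ of $\ct$.

The orbit of every point of this graph satisfies $x(q)=x(0)+m$. By Proposition \ref{Pper}, it lies in the unique leaf $\ct_c$ with $m/q\in\partial\alpha(c)$. Hence the graph of $\eta^*$ is a $q$-periodic leaf. By \eqref{EPX}, its mean torsion is
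$$\bar g(x)=\frac Tq\,\partial_PX_q\big(x/\ell,P(x/\ell)\big).$$
Therefore $\bar g$ and $\bar g^{-1}$ are bounded independently of $q$, and
$$\|\eta^*\|_{C^r}+\|\bar g\|_{C^r}\lesssim\ell^{-r}\lesssim q^{\delta r}.$$
For large $q$, Proposition \ref{Pcollar} applies with $\Lambda$ a constant multiple of $q^{\delta r}$. The width of the collar is then a constant multiple of $q^{-1-\delta r\kappa}$. By \eqref{Edelta} and \eqref{Edist}, the collar contains $\ct$ when $q$ is large. So $\ct$ is regular.

\smallskip
{\it Case (a).} By Proposition \ref{Pper}, the leaf is $q$-periodic for some $q\ge1$. We apply Proposition \ref{Pcollar} to it, with $K$ and $\Lambda$ large.

\smallskip
{\it Case (b).} By \cite[Section 2]{AX}, an equi-Lipschitz flow on $\T^n$ whose rotation vector defines a minimal rotation is bi-Lipschitz conjugate to the corresponding linear flow. This applies here after a constant change of time. So $(f_t)$ is minimal, and $\ct$ is $C^1$ by \cite{Ar}.

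To get (3), we need a continuous invariant metric. We recall the argument, which is a special case of \cite{CNP}. Let $Z_x$ be the closure of the set of all the push-forwards by $(f_t)$ of the Euclidean metric, taken in the bundle of inner products and intersected with the fibre over $x$. The sets $Z_x$ are compact, invariant and upper semi-continuous in $x$. The fibre is the symmetric space $GL_n(\R)/O(n)$, which has non-positive curvature and on which $Df_t$ acts by isometries.

The circumradius of $Z_x$ is invariant and upper semi-continuous, so it is a constant $\varrho$ by minimality. Let $\gamma(x)$ be the circumcentre. If $x'\to x$, then $Z_{x'}$ lies in the ball of radius $\varrho+o(1)$ around $\gamma(x)$. By uniform convexity of the distance, $\gamma(x')\to\gamma(x)$. So $\gamma$ is a continuous invariant metric.\qed

\subsection{Proofs of Theorem \ref{Tdense} and Corollary \ref{CLiouville}}

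The union of the regular leaves is open by definition. It is dense by Proposition \ref{Pper} and case (a) of Theorem \ref{Tleaf}. This proves Theorem \ref{Tdense}.

If $H$ has no conjugate points, it is $C^0$ integrable on $T^*\T^n$ by \cite[Theorem 1]{AABZ}. Let $\mathsf c(x,p)$ be the class of the leaf through $(x,p)$. In smooth Arnol'd-Liouville coordinates, $\mathsf c$ is an invertible affine function of $J$, because $\phi^*(p\,dx)-J\,d\theta$ is closed. So on the union of the regular leaves, $\mathsf c$ is a smooth submersion whose components commute with each other and with $H$.

Choose disjoint closed balls $\overline B(c_i,r_i)$ of regular classes, whose union is dense. Let $b(t)=\exp(-1/(1-t^2))$ for $|t|<1$, and $b(t)=0$ otherwise. The map
$$\Xi_i(c)=b(|c-c_i|/r_i)\,(c-c_i)$$
is a local diffeomorphism on $B(c_i,r_i)$, except on one sphere. Each $\Xi_i\circ\mathsf c$ is smooth and compactly supported on $T^*\T^n$. If $\e_i>0$ decreases fast enough, then $(F_1,\dots,F_n)=\sum_i\e_i\,\Xi_i\circ\mathsf c$ converges in $C^\infty$ and has the required properties.\qed

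\subsection{Proof of Theorem \ref{TLip}}

By \cite[Section 2]{AX}, the flow on each leaf $\ct_c$ of a Lipschitz foliation is equi-Lipschitz, and its rotation vector $\rho(c)$ is continuous in $c$. Case (b) of Theorem \ref{Tleaf} gives the first assertion.

Integrating \eqref{Ecal} along long orbits shows that $\rho(c)\in\partial\alpha(c)$. Fix $k\in\Z^n\setminus\{0\}$. By strict convexity, $k\cdot\rho$ is strictly increasing along the segments of $U$ with direction $k$. So the resonant classes form a null set.

Two forms $\eta_c$ and $\eta_{c'}$ differ exactly by $c-c'$ at some point. Hence \eqref{ELip} implies, for all $x$,
\begin{equation}\label{ELipc}
|\eta_c(x)-\eta_{c'}(x)|\le K^2|c-c'| .
\end{equation}
The resonant leaves thus meet each fibre in a null set, and we conclude by Fubini's theorem.\qed

\medskip
Our method leaves the following undecided.

\begin{prob}
Let $H$ be a smooth $C^0$ integrable Tonelli Hamiltonian, in arbitrary dimension. Is every leaf regular? Is this true at least when $H$ is Lipschitz integrable?
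\end{prob}

For the second question, only the leaves that are resonant and not periodic remain. By Theorem \ref{Tleaf} and \cite[Theorem 1.2]{AX}, it would be enough to find a continuous invariant metric on each of them.

\appendix

\section{A $C^2$ Hamiltonian that is $C^0$ but not Lipschitz integrable}\label{AppA}

We prove Theorem \ref{Texample}. We conjugate $h(\theta,c)=\frac12|c|^2$ infinitely many times. The distortions of the foliation accumulate on one leaf, while the main changes of the Hessian have disjoint supports.

Fix a non-resonant $c_*\in\R^n$. Fix also a smooth function $a$, compactly supported in $(\frac12,\frac32)$, such that $a(y)=1-1/y$ near $1$. Then $b(y)=ya(y)$ satisfies $b''=0$ near $1$.

\subsection{One conjugation}

Let $\delta>0$ be small, and let $D$ be an open ball centred at $c_*$. Let $\vartheta:\R^n\to[0,1]$ be smooth, compactly supported in $D$, and equal to $1$ near $c_*$. Since $n\ge2$, there are $k\in\Z^n$ for which $s=k\cdot c_*$ is positive and arbitrarily small. Here $o(1)$ refers to $s\to0$, which forces $|k|\to\infty$. The constants in $O(\cdot)$ depend only on $a$ and $n$.

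Put $y=k\cdot c/s$ and $\tau=2\pi k\cdot\theta$, and let $c^\perp$ be the projection of $c$ on $k^\perp$. Let $\psi(\theta,c)=(\theta',c')$ be the time-one map of
$$\frac{\delta s}{2\pi|k|^2}\,\vartheta(c^\perp)\,a(y)\sin\tau .$$
For small $s$, this function is supported in $\T^n\times D$. Along its flow, $c^\perp$ is constant and
$$\dot\tau=\delta\vartheta\,a'(y)\sin\tau,\qquad\dot y=-\delta\vartheta\,a(y)\cos\tau .$$
As $c=c^\perp+syk/|k|^2$, we get
\begin{equation}\label{EA1}
\psi=\mathrm{id}+o(1)\text{ in }C^0,\qquad\partial_\theta c'=o(1),\qquad\partial_cc'=\mathrm{Id}+O(\delta)+o(1).
\end{equation}
Moreover
$$w:=h\circ\psi-h=\frac{s^2}{|k|^2}\big(-\delta\vartheta\,b(y)\cos\tau+O(\delta^2)\big),$$
where the remainder is estimated in $C^2$ as a function of $(\tau,y,\vartheta)$. So $w$, $Dw$, $\partial^2_\theta w$ and $\partial_\theta\partial_cw$ are $o(1)$, and
\begin{equation}\label{EA2}
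\partial_c^2w=O\big(\delta\,\mathbf 1_{\{b''(y)\ne0\}}+\delta^2\big)+o(1).
\end{equation}
Finally, $\psi$ preserves the torus $\{c=c_*\}$ and the fibre $\{\theta=0\}$. The Jacobian at $c_*$ of its restriction to this fibre is $e^{-\delta}$.

\subsection{The limit}

Take $\delta_j=\epsilon/j$, with $\epsilon$ small. We choose maps $\psi_j$ as above by induction, and we set
$$\Theta_j=\psi_j\circ\dots\circ\psi_1,\qquad H_j=h\circ\Theta_j.$$
Let $I_j$ be the $c$-component of $\Theta_j$. We take the ball $D_{j+1}\subset D_j$ so small that $b''(y_j)=0$ on $\psi_j^{-1}(\T^n\times D_{j+1})$. We take $s_j$ small enough, in terms of all the previous choices, for the requirements below.

By \eqref{EA1}, $\sup|DI_j|\le(1+O(\delta_j))\sup|DI_{j-1}|$. So $|DI_j|=O(j^{1/4})$ if $\epsilon$ is small. We have $H_j-H_{j-1}=w_j\circ\Theta_{j-1}$. By \eqref{EA2}, we can arrange that $\|H_j-H_{j-1}\|_{C^1}\le\epsilon2^{-j}$ and
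$$D^2(H_j-H_{j-1})=O\big(\epsilon j^{-1/2}\mathbf 1_{E_j}+\epsilon^2j^{-3/2}\big),$$
where $E_j=\Theta_{j-1}^{-1}\big((\T^n\times D_j)\cap\{b''(y_j)\ne0\}\big)$. The sets $E_j$ are pairwise disjoint, by the choice of the balls. Hence $H_j$ converges in $C^2$ to a function $H$ with $\|H-h\|_{C^2}=O(\epsilon)$. This limit is Tonelli.

By \eqref{EA1}, we can also arrange that $\Theta_j$ and $\Theta_j^{-1}$ converge uniformly, and that the level sets $\{I_j=c\}$ are graphs that converge in $C^1$, uniformly in $c$. These graphs are Lagrangian of class $c$, because $\Theta_j$ is Hamiltonian. The limit $\Theta$ is a homeomorphism that conjugates the flows of $H$ and $h$. The tori $\Theta^{-1}(\T^n\times\{c\})$ are the graphs of closed $C^1$ forms $\eta_c$ of class $c$. So $H$ is $C^0$ integrable on $T^*\T^n$.

The Jacobian of $I_j(0,\cdot)$ at $c_*$ is $\exp(-\delta_1-\dots-\delta_j)$, which tends to $0$. So there are pairs $p_j\ne p_j'$, tending to $c_*$, such that
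$$\frac{|I_j(0,p_j)-I_j(0,p'_j)|}{|p_j-p_j'|}\longrightarrow0 .$$
We take the conjugations after the $j$-th one so close to the identity that they at most double this ratio. Then $c\mapsto\eta_c(0)$ is not Lipschitz on any neighbourhood of $c_*$.

Suppose that $H$ is Lipschitz integrable on a neighbourhood of the graph of $\eta_{c_*}$. The flow is minimal on a dense set of the graphs of the $\eta_c$. By the argument that ends Section \ref{S3}, near the graph of $\eta_{c_*}$ the leaves of the Lipschitz foliation are these graphs. Then \eqref{ELipc} holds, which is a contradiction.\qed

\begin{thebibliography}{99}

\bibitem{AK} D.~V.~Anosov and A.~B.~Katok. {\it New examples in smooth ergodic theory. Ergodic diffeomorphisms.} Trans. Moscow Math. Soc. 23 (1970), 1--35.

\bibitem{AABZ} M.~Arcostanzo, M.-C.~Arnaud, P.~Bolle and M.~Zavidovique. {\it Tonelli Hamiltonians without conjugate points and $C^0$ integrability.} Math. Z. 280 (2015), 165--194.

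\bibitem{Ar} M.-C.~Arnaud. {\it Fibr\'es de Green et r\'egularit\'e des graphes $C^0$-lagrangiens invariants par un flot de Tonelli.} Ann. Henri Poincar\'e 9 (2008), 881--926.

\bibitem{ASZ} M.-C.~Arnaud, X.~Su and M.~Zavidovique. {\it Integrability for conformally symplectic systems.} arXiv:2609.06039.

\bibitem{AX} M.-C.~Arnaud and J.~Xue. {\it A $C^1$ Arnol'd-Liouville theorem.} arXiv:1612.08755.

\bibitem{ADK} A.~Avila, J.~De Simoi and V.~Kaloshin. {\it An integrable deformation of an ellipse of small eccentricity is an ellipse.} Ann. of Math. 184 (2016), 527--558.

\bibitem{BK} D.~Bernstein and A.~Katok. {\it Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians.} Invent. Math. 88 (1987), 225--241.

\bibitem{BI} D.~Burago and S.~Ivanov. {\it Riemannian tori without conjugate points are flat.} Geom. Funct. Anal. 4 (1994), 259--269.

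\bibitem{Ch} D.~Chen. {\it On total flexibility of local structures of Finsler tori without conjugate points.} arXiv:1310.7299.

\bibitem{CNP} D.~Coronel, A.~Navas and M.~Ponce. {\it On bounded cocycles of isometries over minimal dynamics.} J. Mod. Dyn. 7 (2013), 45--74.

\bibitem{CK} C.~Croke and B.~Kleiner. {\it On tori without conjugate points.} Invent. Math. 120 (1995), 241--257.

\bibitem{F} A.~Fathi. {\it Weak KAM Theorem in Lagrangian Dynamics.} Preliminary version 10, 2008.

\bibitem{He} J.~Heber. {\it On the geodesic flow of tori without conjugate points.} Math. Z. 216 (1994), 209--216.

\bibitem{LS} R.~de la Llave and M.~Saprykina. {\it Convergence of the Birkhoff normal form sometimes implies convergence of a normalizing transformation.} Ergodic Theory Dynam. Systems 42 (2022), 1166--1187.

\bibitem{Lo} P.~Lochak. {\it Canonical perturbation theory via simultaneous approximation.} Russian Math. Surveys 47 (1992), no.~6, 57--133.

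\bibitem{Mac} R.~S.~MacKay. {\it Renormalisation in Area-Preserving Maps.} World Scientific, 1993.

\bibitem{M} J.~N.~Mather. {\it Action minimizing invariant measures for positive definite Lagrangian systems.} Math. Z. 207 (1991), 169--207.

\end{thebibliography}

\end{document}
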